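\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\def\R{\mathbb R}
\def\MCP{{\rm MCP}}
\def\cut{{\rm cut}}
\def\vol{{\rm vol}}
\def\Ric{{\rm Ric}}
\def\Id{{\rm Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Hess}{Hess}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Measure contraction below the Heisenberg exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the rectifiability theorem of Cheeger and Colding, and the constant dimension theorem of Colding and Naber, to possibly collapsed limits of Riemannian $n$-manifolds which only satisfy a measure contraction property $\MCP(K,N)$, with $N$ below a threshold $N_n>n$. No lower bound on the Ricci curvature is available in this class. In dimension three the optimal threshold is $5$, the curvature exponent of the Heisenberg group.
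\end{abstract}

\section{Introduction}

The measure contraction property $\MCP(K,N)$ of Ohta \cite{ohta} and Sturm \cite{sturm06} is a weak form of Ricci lower bound which applies to both Riemannian and sub-Riemannian spaces. Juillet \cite{juillet} showed that the three-dimensional Heisenberg group satisfies $\MCP(0,N)$ exactly when $N\geq 5$. Many other Carnot groups satisfy such a property \cite{rifford,rizzi,br}, though not all \cite{borzarizzi}. Rifford \cite[Section 4.2]{rifford} observed that the standard Riemannian approximations of the Heisenberg group also satisfy $\MCP(0,5)$. Thus a sub-Riemannian space can be a limit of Riemannian $3$-manifolds satisfying $\MCP(0,5)$. We show that no such degeneration occurs with a smaller exponent, and that there is a gap of this kind in every dimension. We begin with the meaning of the condition on a manifold.\\

Let $(M,g)$ be a complete connected Riemannian manifold of dimension $n\geq 2$, without boundary, equipped with its volume measure. For a unit vector $u\in T_xM$, let $t_{\cut}(u)$ be the cut time, and write the volume in polar coordinates around $x$ as $D(t,u)\,dt\,du$. Throughout the paper $K\leq 0$, which is no loss of generality. We set $s_0(t)=t$, $s_K(t)=\sinh(\sqrt{-K}t)/\sqrt{-K}$ if $K<0$, and
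$$
\beta_t(L):=t\left[\frac{s_K\bigl(tL/\sqrt{N-1}\bigr)}{s_K\bigl(L/\sqrt{N-1}\bigr)}\right]^{N-1},\qquad \kappa:=\sqrt{(N-1)|K|}.
$$

\begin{definition}\label{DEFmcp}
A metric measure space $(X,d,\mu)$ satisfies $\MCP(K,N)$ if, for every $x\in X$ and every Borel set $A$ with $0<\mu(A)<\infty$, there is a measure $\Pi$ on the minimizing geodesics $\gamma:[0,1]\to X$ issued from $x$ such that, with $e_t(\gamma):=\gamma(t)$,
$$
(e_1)_\#\Pi=\mu|_A,\qquad (e_t)_\#\bigl(\beta_t(d(x,\gamma(1)))\,\Pi\bigr)\leq\mu\quad\forall t\in[0,1].
$$
\end{definition}

On $M$ this says that $D(t,u)/s_K(t/\sqrt{N-1})^{N-1}$ is nonincreasing on $(0,t_{\cut}(u))$. In particular, the function $d_x:=d(x,\cdot)$ satisfies
\begin{equation}\label{lapM}
\Delta d_x\bigl(\exp_x(tu)\bigr)=\frac{\dot D(t,u)}{D(t,u)}\leq\frac{N-1}{t}+\kappa\qquad\forall t\in\bigl(0,t_{\cut}(u)\bigr).
\end{equation}
For $N=n$ the condition is equivalent to $\Ric_g\geq K$ \cite{ohta}. For $N>n$ it gives no lower bound on the Ricci tensor, and limits of such manifolds may fail every curvature-dimension condition (see Section \ref{SECexample}).

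\begin{definition}
An $(n,K,N)$-limit space is a pointed measured Gromov--Hausdorff limit of complete Riemannian $n$-manifolds satisfying $\MCP(K,N)$, each equipped with a constant multiple of its volume.

A space $(X,d,\mu)$ is $k$-rectifiable if, up to a $\mu$-null set, it is a countable union of Borel sets which are bi-Lipschitz to subsets of $\R^k$ and on which $\mu\ll\mathcal H^k$.
\end{definition}

For $N=n$, limit spaces are $k$-rectifiable for some $k$, by the work of Cheeger--Colding \cite{cc} and Colding--Naber \cite{cn}. This was extended to RCD spaces by Mondino--Naber \cite{mn} and Bru\`e--Semola \cite{bs}, and rectifiability under Kato bounds on the Ricci curvature is due to Carron--Mondello--Tewodrose \cite{cmt}. These results rest on the Bochner inequality and the splitting theorem, and neither is available under measure contraction (see \cite{kr}). For $\MCP(K,N)$ spaces, rectifiability is known when the measure has finite $N$-dimensional density. This is due to Li \cite{li}, after Magnabosco--Mondino--Rossi \cite{mmr}. That hypothesis forces the dimension to equal $N$, whereas here $N$ is larger than the dimension and collapsing is allowed. Our main result is the following.

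\begin{theorem}\label{THM1}
For every $n\geq2$ there is $N_n>n$, with
$$
N_2=\infty\qquad\mbox{and}\qquad N_3=5,
$$
with the following property. If $N<N_n$ and $(X,d,\mu)$ is an $(n,K,N)$-limit space, then there is an integer $k\leq n$ such that $X$ is $k$-rectifiable and, at $\mu$-almost every point, every tangent cone is isometric to $\R^k$.
\end{theorem}

By Rifford's example, the conclusion fails for $n=3$ and $N=5$. For $n\geq4$ our value of $N_n$ is close to $n$, and we do not claim that it is optimal.

Theorem \ref{THM1} is the combination of the next two results. The first says that, below the threshold, the exponent $N$ improves to $n$ at the cost of a multiplicative constant.

\begin{theorem}\label{THM2}
Let $M$ be a complete Riemannian $n$-manifold satisfying $\MCP(K,N)$ with $N<N_n$. Then for every $R>0$ and every unit vector $u$,
$$
D(t,u)\leq C\,t^{n-1}\qquad\forall t<\min\{R,t_{\cut}(u)\},
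$$
where $C$ depends only on $n$, $N$ and $\kappa R$. In particular, if $K=0$, then $\vol\,B(x,r)\leq C(n,N)\,r^n$ for all $x$ and $r$.
\end{theorem}

This is also sharp for $n=3$, since left-invariant metrics on the Heisenberg group have volume growth $r^4$. The second result holds for every exponent.

\begin{theorem}\label{THM3}
Let $N,\Lambda<\infty$. The conclusion of Theorem \ref{THM1} holds for every limit of complete Riemannian $n$-manifolds which satisfy $\MCP(K,N)$ and
\begin{equation}\label{bishop}
D(t,u)\leq\Lambda\,t^{n-1}\qquad\forall u,\ \forall t<\min\{1,t_{\cut}(u)\}.
\end{equation}
\end{theorem}

The number $5$ has an elementary origin. If Theorem \ref{THM2} fails in dimension three, the Jacobi fields along some geodesic produce a nonconstant real function $w$ which, on most intervals, essentially satisfies $\sup|w-\mbox{mean}|^2\leq(N-2)\cdot\mbox{variance}$. For an affine function the ratio is $3$, and we show that no function does better, however rough it is. In the proof of Theorem \ref{THM3}, an estimate of Alexandrov--Bakelman--Pucci type replaces the splitting theorem.

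Section \ref{SECprelim} collects the first order calculus that we need on limit spaces. Theorems \ref{THM2} and \ref{THM3} are proved in Section \ref{SECproof}. Section \ref{SECcomments} gives an example and some questions.

\section{Preliminaries}\label{SECprelim}

In this section $N$ is arbitrary. The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Limit spaces}\label{SEClimit}

Limit spaces are proper, geodesic and locally doubling, they satisfy $\MCP(K,N)$, and they form a compact class once their measures are normalized \cite{ohta}. Their tangent cones are limit spaces satisfying $\MCP(0,N)$. We leave aside the space reduced to a point. We shall use the following known facts.

\begin{itemize}
\item[(F1)] For every ball $B$ there is a random minimizing geodesic $\gamma$ whose endpoints are independent and uniformly distributed in $B$, and such that the law of $\gamma(t)$ is at most $C\mu$ for all $t\in[0,1]$. On a manifold this follows by contracting toward $\gamma(0)$ if $t\geq1/2$ and toward $\gamma(1)$ if $t\leq1/2$, and it passes to the limit.

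\item[(F2)] Limit spaces support a local Poincar\'e inequality with uniform constants \cite{renesse}, \cite[Section 9]{cheeger}. By Cheeger's theorem \cite{cheeger}, they are covered up to a null set by countably many charts $(U,\varphi)$. Here $\varphi:X\to\R^k$ is Lipschitz, and for every Lipschitz $f$ and almost every $x\in U$ there is a unique $P\in\R^k$ such that
\begin{equation}\label{diff}
f(y)-f(x)=P\cdot\bigl(\varphi(y)-\varphi(x)\bigr)+o\bigl(d(x,y)\bigr).
\end{equation}
We call $k$ the rank of $X$ at the points of $U$. The pointwise Lipschitz constant $\|P\|_x^*:=\Lip(P\cdot\varphi)(x)$ is a norm for almost every $x\in U$.

\item[(F3)] (Cheeger--Kleiner--Schioppa \cite{cks}.) For almost every $x\in U$, every sequence of rescalings of $(X,\varphi)$ at $x$ subconverges to a submetry $\hat\varphi:Y\to(\R^k,\|\cdot\|_x)$, where $\|\cdot\|_x$ is dual to $\|\cdot\|_x^*$. This means that $\hat\varphi$ is $1$-Lipschitz and that, for all $y\in Y$ and $p\in\R^k$, there is $y'$ with $\hat\varphi(y')=\hat\varphi(y)+p$ and $d(y,y')=\|p\|_x$.

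\item[(F4)] (De Philippis--Marchese--Rindler \cite{dmr}.) $\varphi_\#(\mu|_U)$ is absolutely continuous with respect to the Lebesgue measure.
\end{itemize}

\subsection{Laplacian comparison}

A limit space is called Hilbertian if almost all the norms $\|\cdot\|_x$ are Euclidean. Then $|\nabla f|:=\Lip f$ comes from a bilinear form $\langle\nabla f,\nabla g\rangle$. For a locally Lipschitz $f$, we write $\Delta f\leq h$ if
$$
-\int\langle\nabla f,\nabla\chi\rangle\,d\mu\leq\int h\chi\,d\mu
$$
for all Lipschitz $\chi\geq0$ with compact support. As usual, this property is preserved under minima of finitely many functions. The next lemma is standard (see \cite{gigli}), and we recall its proof.

\begin{lemma}\label{LEMlap}
On a Hilbertian limit space, $\Delta(d_x^2/2)\leq N+\kappa\,d_x$ for every $x$.
\end{lemma}

\begin{proof}
Fix $\chi$ and take $\Pi$ as in Definition \ref{DEFmcp}, with $A$ a ball containing the support of $\chi$. Write $L=d_x(\gamma(1))$. The function $|\nabla(d_x+\varepsilon\chi)|$ is an upper gradient of $d_x+\varepsilon\chi$, and the corresponding inequality along $\gamma|_{[t,1]}$ is an equality for $\varepsilon=0$. Letting $\varepsilon\to0^\pm$, we get
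$$
\chi(\gamma(1))-\chi(\gamma(t))=L\int_t^1\langle\nabla d_x,\nabla\chi\rangle(\gamma(s))\,ds\qquad\mbox{for $\Pi$-a.e. }\gamma.
$$
Moreover $\int\beta_t(L)\chi(\gamma(t))\,d\Pi\leq\int\chi(\gamma(1))\,d\Pi$ and $\beta_t(L)\geq t^Ne^{-\kappa(1-t)L}$. As $s\to1$, the densities of $(e_s)_\#\Pi$ are bounded and converge weakly-$*$ to $1_A$. We conclude by dividing by $1-t$ and letting $t\to1$.
\end{proof}

We also need a mean value inequality. There are constants $C,\lambda$ such that, if $u\geq0$ is Lipschitz and $\Delta u\leq A$ on $B(x,\lambda r)$, with $A\geq0$ and $\kappa r\leq1$, then
\begin{equation}\label{mean}
\frac{1}{\mu(B(x,r))}\int_{B(x,r)}u\,d\mu\leq C\bigl(u(x)+Ar^2\bigr).
\end{equation}
Indeed, $e^{t/r^2}(u+Ar^2)$ is a supersolution of the heat equation. By doubling and the Poincar\'e inequality, the Dirichlet heat kernel of $B(x,\lambda r)$ with pole $x$ at time $r^2$ is at least $c/\mu(B(x,r))$ on $B(x,r)$ \cite{sturm96}. Colding and Naber use the same argument in \cite{cn}.

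\subsection{Semicontinuity of the rank}

\begin{lemma}\label{LEMrank}
Let $X_i$ be Hilbertian $(n,K,N)$-limit spaces converging to $X$. Assume that, in every ball of fixed radius around the base point, the measure of the set where $X_i$ has rank $>k$ tends to $0$. Then $X$ is Hilbertian and has rank $\leq k$ almost everywhere.
\end{lemma}

\begin{proof}
Blow up $X$ at a point where (F3) holds, to get a submetry $\psi:Y\to(\R^l,\|\cdot\|)$ vanishing at the base point. By a diagonal argument, $Y$ is the limit of rescalings $Y_j$ of some of the $X_i$, which satisfy the same assumption and have constants $\kappa_j\to0$.

If $\|P\|^*=1$, then $P\cdot\psi=d(\cdot,\{P\cdot\psi\leq-R\})-R$ on the ball of radius $R$. Approximate these sets by finite subsets of $Y_j$, and let $R\to\infty$ slowly. By Lemma \ref{LEMlap} we obtain, for every $P\in\R^l$, functions $b_j^P$ on $Y_j$ such that, on each fixed ball and for large $j$,
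$$
b_j^P\to P\cdot\psi\mbox{ uniformly},\qquad|\nabla b_j^P|=\|P\|^*,\qquad\Delta b_j^P\leq o(1).
$$
Suppose that $|f_j|\leq\varepsilon_j$ and $\Delta f_j\leq\varepsilon_j$ on the ball of radius $2$, with $\varepsilon_j\to0$. Testing with $\chi^2(\varepsilon_j-f_j)$, where $\chi$ is a cutoff, shows that $\nabla f_j\to0$ in $L^2$ of the unit ball. This applies to any positive combination of the functions $b_j^P$ whose vectors add up to zero. Hence, for every $P$,
$$
\Bigl|\sum_{a=1}^lP_a\nabla b_j^{e_a}\Bigr|^2-\bigl(\|P\|^*\bigr)^2\longrightarrow0\quad\mbox{in $L^1$ of the unit ball}.
$$
So $(\|\cdot\|^*)^2$ is a limit of quadratic forms, and the norm is Euclidean. Moreover the Gram matrix of the $\nabla b_j^{e_a}$ converges in mean to a positive definite matrix. Thus $Y_j$ has rank $\geq l$ on most of the unit ball, and $l\leq k$.
\end{proof}

Taking manifolds for the $X_i$, we see that every $(n,K,N)$-limit space is Hilbertian and has rank $\leq n$. So Lemmas \ref{LEMlap}--\ref{LEMrank} and (\ref{mean}) apply to all limit spaces.

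\subsection{Absence of branching}

For RCD spaces the following statement is due to Deng \cite{deng}. The proof below uses only the Laplacian comparison.

\begin{lemma}\label{LEMbranch}
Let $Y$ be a limit space satisfying $\MCP(0,N)$. If $x$ is a midpoint of both pairs $(o,y_1)$ and $(o,y_2)$, then $y_1=y_2$.
\end{lemma}

\begin{proof}
For $t\in(0,1)$ and $i=1,2$, set
$$
f=\frac{d_o^2}{2t},\qquad g_i=\frac{d_{y_i}^2}{2(1-t)},\qquad u_i=f+g_i-\frac12d(o,y_i)^2\geq0.
$$
The function $u_i$ vanishes exactly at the $t$-intermediate points of $(o,y_i)$. If $y_1\neq y_2$, there is therefore $t_1\in(1/2,1)$ at which $\inf_Y(u_1+u_2)>0$. We work with $t\in[1/2,t_1]$, and our constants do not depend on $\varepsilon\in(0,1)$. Set
$$
a=\varepsilon+2u_1+u_2,\qquad b=\varepsilon+u_1+2u_2,\qquad q=N+1,\qquad Z(t)=\int_Ya^{-q}\,d\mu.
$$
The functions $a$ and $b$ are comparable and grow quadratically, while volumes grow at most like $R^N$. This justifies the integrations by parts below. Testing $\Delta a\leq C$ with $a^{-q}$ and $\Delta b\leq C$ with $b^{-q}$ gives
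\begin{equation}\label{cacc}
\int a^{-q-1}\bigl(|\nabla u_1|^2+|\nabla u_2|^2\bigr)\,d\mu\leq CZ.
\end{equation}
Since $\partial_tf=-\frac12|\nabla f|^2$ and $\partial_tg_i=\frac12|\nabla g_i|^2$, we have
$$
\partial_tu_i=\tfrac12|\nabla u_i|^2-\langle\nabla f,\nabla u_i\rangle=\langle\nabla g_1,\nabla u_i\rangle+\tfrac12|\nabla u_i|^2-\langle\nabla u_1,\nabla u_i\rangle.
$$
By (\ref{cacc}) and $\Delta g_1\leq C$, it follows that
$$
Z'\geq\int\langle\nabla g_1,\nabla(a^{-q})\rangle\,d\mu-CZ\geq-CZ.
$$
Hence $Z(1/2)\leq CZ(t_1)\leq C$. But at time $1/2$ we have $a\leq C\varepsilon$ on $B(x,\varepsilon)$, a ball of measure at least $c\varepsilon^N$. So $Z(1/2)\geq c/\varepsilon$, which is absurd for small $\varepsilon$.
\end{proof}

\section{Proof of the results}\label{SECproof}

\subsection{Proof of Theorem \ref{THM2}}

We reduce the theorem to a statement about paths of matrices. We write $G_I$ for the average of a function $G$ on an interval $I$.

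\begin{proposition}\label{PROPmatrix}
For every $\ell\geq1$ there is $\nu_\ell>\ell$, with $\nu_1=\infty$ and $\nu_2=4$, such that the following holds for $\nu<\nu_\ell$. Let $G$ be a continuous path of positive definite $\ell\times\ell$ matrices on a compact interval $W$. Assume that for every $I=[s,t]\subset W$,
\begin{equation}\label{RH}
\tr\bigl(G_I^{-1}G(s)\bigr)\leq\nu\qquad\mbox{and}\qquad\tr\bigl(G_I^{-1}G(t)\bigr)\leq\nu.
\end{equation}
Then $\max_W\det G\geq c(\ell,\nu)\det G_W$.
\end{proposition}

Assume this for the moment, and set $\ell=n-1$ and $N_n:=\nu_{n-1}+1$. Let $\gamma:[0,1]\to M$ be a geodesic of length at most $R$ which stops before its cut point. In a parallel orthonormal frame of $\dot\gamma^\perp$, let $J_s(t)$ be the Jacobi matrix with $J_s(s)=0$ and $\dot J_s(s)=\Id$. Set $\mathcal D(s,t)=|\det J_s(t)|$. We have to bound $\mathcal D(0,1)$. The function $\mathcal D$ is symmetric, so (\ref{lapM}) gives, for $s<t$,
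\begin{equation}\label{twoends}
\partial_t\log\mathcal D\leq\frac{N-1}{t-s}+\kappa R,\qquad-\partial_s\log\mathcal D\leq\frac{N-1}{t-s}+\kappa R.
\end{equation}
Let $j=\det J_0$. Since $d_{\gamma(0)}+d_{\gamma(1)}$ is minimal along $\gamma$, its Laplacian is nonnegative there. With (\ref{lapM}) this yields $|\dot j/j|\leq C_1:=4N+\kappa R$ on $[1/2,3/4]$. Set $G=(J_0^TJ_0)^{-1}$. Reduction of order gives
$$
J_s(t)=J_0(t)\Bigl(\int_s^tG\Bigr)J_0(s)^T,\qquad\mbox{hence}\qquad\mathcal D(s,t)=j(s)\,j(t)\det\int_s^tG.
$$
By (\ref{twoends}), $G$ satisfies (\ref{RH}) on $W=[1/2,1/2+\delta]$ with $\nu=N-1+2C_1\delta$. We fix $\delta\leq1/4$ so small that $\nu<\nu_\ell$. Since $\det G=j^{-2}$, Proposition \ref{PROPmatrix} gives $\mathcal D(1/2,1/2+\delta)\leq C$. Integrating (\ref{twoends}) gives $\mathcal D(0,1)\leq C\delta^{1-N}e^{\kappa R}$, which proves the theorem.\\

The case $\ell=2$ of Proposition \ref{PROPmatrix} relies on the next lemma. For a real function $w$, we denote by $m_I$ and $\sigma_I^2$ its mean and its variance on $I$.

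\begin{lemma}\label{LEMband}
For every $A\in[1,3)$ there are $\eta\in(0,1/4)$ and $\Theta>1$ with the following property. There exist no continuous piecewise affine $w:[0,1]\to\R$, measurable set $B$ with $|B|\leq\eta$, and number $H_1>0$ such that
\begin{itemize}
\item[(i)] the oscillation of $w$ exceeds $\Theta H_1$ on both $[0,\eta]$ and $[1-\eta,1]$;
\item[(ii)] $\sup_I|w-m_I|^2\leq A\sigma_I^2$ for every interval $I\not\subset B$ with $\osc_Iw\geq H_1$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMband}]
Assume that they exist. For $a\in\R$ and $H\in[H_1,\Theta H_1]$, consider the connected components $I$ of $\{a<w<a+H\}$ and the polynomial
$$
Q_{a,H}(x)=\Bigl(\frac{2(x-a)}{H}-1\Bigr)^2-\frac13\geq-\frac13.
$$
Given a family of such components, we call
$$
\iint\sum_I|I|\,\frac{da\,dH}{H^2}\quad\mbox{its mass, and}\quad\iint\sum_I\int_IQ_{a,H}(w(t))\,dt\,\frac{da\,dH}{H^2}\quad\mbox{its weight}.
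$$
Integrating first in $a$, we see that the family of all components has mass $\log\Theta$ and weight $0$.

We discard the components contained in $B\cup[0,\eta]\cup[1-\eta,1]$. Their mass is at most $3\eta\log\Theta$, and by (i) they include the components containing $0$ or $1$. A remaining component is a \emph{crossing} if $w$ takes different values at its two ends, and an \emph{excursion} otherwise.

On a crossing the oscillation is $H$, so (ii) gives $\sigma_I^2\geq H^2/(4A)$. The average of $Q_{a,H}(w)$ on $I$ is then at least $1/A-1/3>0$.

For excursions, it suffices to treat those with $w=a$ at both ends. The others are symmetric, since the change of variable $a\mapsto a+H$ preserves the measure. Let $h=\osc_Iw$. For fixed $a$, the interval $I$ is a component for every $H>h$. We distinguish three cases.
\begin{itemize}
\item If $h<H_1$, then $Q_{a,H}(w)\geq3/10$ on $I$ when $H\geq10H_1$. We discard the components with $H<10H_1$, of mass at most $\log10$.
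\item If $h>\Theta H_1/20$, we discard the component. The mass involved is at most $\log20$.
\item Otherwise, set $\xi=(w-a)/h$ and $r=h/H$. After integration in $H$, the interval $I$ contributes at most $|I|/h$ to the mass, and it contributes
$$
\frac1h\int_{h/(\Theta H_1)}^1\int_I\Bigl((2r\xi-1)^2-\frac13\Bigr)dt\,dr\ \geq\ \frac{|I|}{h}\Bigl(\frac43(m^2+\sigma^2)-2m+\frac23-\frac1{30}\Bigr)
$$
to the weight. Here $m$ and $\sigma^2$ are the mean and variance of $\xi$. By (ii), $\sigma^2\geq\max(m,1-m)^2/3$. So $\frac43(m^2+\sigma^2)-2m+\frac23$ is at least $5/48$ if $m\geq1/2$, and at least $1/9$ if $m\leq1/2$. The contribution to the weight is therefore at least $|I|/(15h)$.
\end{itemize}
Set $c_0=\min\{1/A-1/3,\,1/15\}$ and $S=3\eta\log\Theta+\log200$. We have shown that
$$
0\geq c_0(\log\Theta-S)-S/3.
$$
This is false if $\eta$ is small and $\Theta$ is large, in terms of $A$ only.
\end{proof}

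\begin{proof}[Proof of Proposition \ref{PROPmatrix}]
The case $\ell=1$ is trivial, so let $\ell\geq2$ and $\ell\leq\nu\leq\ell+2$. The statement is invariant under affine changes of time and under $G\mapsto TGT^T$. We may thus assume $W=[0,1]$ and $G_W=\Id$.

By convexity of the matrix inverse, cutting $I$ at a point $t$ shows that $\tr(G_I^{-1}G(t))\leq\nu$ for every $t\in I$. Also, (\ref{RH}) bounds the derivatives of $\log\det\int_s^tG$ in $s$ and $t$. Hence for $J\subset I$,
\begin{equation}\label{sub}
\tr(G_I^{-1}G_J)\leq\nu,\qquad G_J\leq\nu G_I,\qquad\det G_J\geq\bigl(|J|/|I|\bigr)^2\det G_I.
\end{equation}
Suppose that $\det G<\tau^L$ on $[0,1]$. We derive a contradiction for suitable $\tau\in(0,1/8]$ and $L\in\mathbb N$ depending only on $\ell$ and $\nu$. For $0\leq i\leq L$, let $\mathcal P_i$ be the set of maximal dyadic intervals $I$ with $\det G_I\leq\tau^i$. These are nested finite partitions of $[0,1]$. Let $G_i(t)=G_I$ for $t\in I\in\mathcal P_i$. Then $(G_i)$ is a martingale, and by (\ref{sub}),
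\begin{equation}\label{stop}
\tau^i/4\leq\det G_i\leq\tau^i.
\end{equation}

\noindent\emph{The case $\ell\geq3$.} Take $\tau=1/8$ and $L=\ell^2+1$. For $i\leq j$, the function $\tr(G_i^{-1}G_j)$ is at most $\nu$ and has mean $\ell$. So it is within $2(\nu-\ell)$ of $\ell$ in $L^1$. We can therefore fix $t$ at which all these functions are within $2(L+1)^2(\nu-\ell)$ of $\ell$. Consider at this point the $L\times L$ matrix
$$
\Gamma_{ij}=\tr\bigl((G_{i+1}^{-1}-G_i^{-1})G_j\bigr),\qquad0\leq i,j<L.
$$
Its entries are bounded in terms of $\ell$, by (\ref{sub}) and (\ref{stop}). Those with $j>i$ are $O(\nu-\ell)$. The diagonal ones are at least $\ell(2^{1/\ell}-1)$, by (\ref{stop}) and the arithmetic-geometric inequality. So $\Gamma$ is invertible if $\nu-\ell$ is small enough in terms of $\ell$. But its rank is at most $\ell^2<L$.

\medskip
\noindent\emph{The case $\ell=2$, $\nu<4$.} Fix $A\in(\nu-1,3)$ and take $\eta,\Theta$ from Lemma \ref{LEMband}. We choose $\varepsilon<\eta/4$ small, then $\tau$ small, and $L$ such that $(1-\varepsilon^8/8)^L<1/2$. The constants in $O(\cdot)$ are absolute.

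\smallskip
\emph{Step 1: making the first entry almost constant.} The upper left entry $g_i$ of $G_i$ is a martingale with mean $1$ and values in $(0,4]$. So $\int\sqrt{g_L}\geq1/2$. A positive function $F$ with mean $1$ and mean deviation $>\varepsilon^4$ has $\sqrt F$ of mean $\leq1-\varepsilon^8/8$, by the Cauchy--Schwarz inequality. Hence there are $i<L$ and $I\in\mathcal P_i$ on which $|g_{i+1}/g_i-1|$ has mean $\leq\varepsilon^4$.

We rescale this interval to $[0,1]$ and normalize $G_{[0,1]}=\Id$ again, using a lower triangular matrix $T$. For every interval $I$, write
$$
G_I=g_I\begin{pmatrix}1&w_I\\ w_I&w_I^2+h_I^2\end{pmatrix},\qquad\mbox{so that }\det G_I=g_I^2h_I^2\mbox{ and }g_I\leq4.
$$
We now have a finite partition $\mathcal P$ of $[0,1]$ such that
$$
\det G_J\leq4\tau\quad\forall J\in\mathcal P,\qquad\sum_{J\in\mathcal P}|J|\,|g_J-1|\leq\varepsilon^4.
$$
The first inequality of (\ref{sub}) reads
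\begin{equation}\label{coord}
\frac{g_J}{g_I}\Bigl(1+\frac{(w_J-w_I)^2+h_J^2}{h_I^2}\Bigr)\leq\nu\qquad(J\subset I).
\end{equation}
If $I$ is a union of intervals $J\in\mathcal P$, then, summing over these with the weights $p_J=|J|/|I|$,
\begin{equation}\label{moments}
\sum p_Jg_J=g_I,\quad\sum p_Jg_J(w_J-w_I)=0,\quad\sum p_Jg_J\bigl((w_J-w_I)^2+h_J^2\bigr)=g_Ih_I^2.
\end{equation}

\emph{Step 2: the function $w$.} Call $J\in\mathcal P$ good if $|g_J-1|\leq\varepsilon^2$, and call core of a good $J$ the concentric closed interval of length $(1-\varepsilon^2)|J|$. The complement $E$ of the cores has measure at most $2\varepsilon^2$. Let $w$ be equal to $w_J$ on the core of each good $J$, affine between consecutive cores, and constant before the first core and after the last one. Let $B$ be the union of the intervals in which $E$ has density $>\varepsilon$. By the maximal inequality, $|B|\leq4\varepsilon<\eta$.

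Let $I\not\subset B$ be an interval. Let $J_-$ be the last good interval whose core contains a point $\leq\inf I$, and $J_+$ the first one whose core contains a point $\geq\sup I$. Let $\hat I$ be the interval going from the left end of $J_-$ to the right end of $J_+$; we use $0$, respectively $1$, if one of them does not exist. Then $I\subset\hat I\subset I\cup J_-\cup J_+\cup E$, and $|E\cap\hat I|\leq\varepsilon|\hat I|$. The values of $w$ on $I$ are convex combinations of the $w_J$ with $J\subset\hat I$ good. There are two cases.

\smallskip
(a) \emph{Some good $J\subset\hat I$ has $|J|\geq\varepsilon|\hat I|$.} Then (\ref{sub}) gives $\det G_{\hat I}\leq4\tau/\varepsilon^2$ and $g_{\hat I}\geq1/8$. By (\ref{coord}), $\osc_Iw=O(h_{\hat I})=O(\sqrt\tau/\varepsilon)$.

\smallskip
(b) \emph{There is no such $J$.} Then $|I\setminus E|\geq(1-3\varepsilon)|\hat I|$, so $g_{\hat I}=1+O(\varepsilon)$. By (\ref{coord}),
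$$
\sup_I|w-w_{\hat I}|^2\leq\bigl(\nu-1+O(\varepsilon)\bigr)h_{\hat I}^2.
$$
Again by (\ref{coord}), the quantities averaged in the last two sums of (\ref{moments}) for $\hat I$ are $O(h_{\hat I})$ and $O(h_{\hat I}^2)$, whether $J$ is good or not. Since $h_J^2=O(\tau)$ for good $J$, we deduce
$$
|m_I-w_{\hat I}|=O(\varepsilon)h_{\hat I},\qquad\sigma_I^2\geq\bigl(1-O(\varepsilon)\bigr)h_{\hat I}^2-O(\tau).
$$

\emph{Step 3: conclusion.} Set $H_1=\tau^{1/4}$. If $I\not\subset B$ and $\osc_Iw\geq H_1$, then for small $\tau$ we are in case (b), and $h_{\hat I}\geq H_1/4$. The term $O(\tau)$ is then at most $\varepsilon h_{\hat I}^2$, so
$$
\sup_I|w-m_I|^2\leq\bigl(\nu-1+O(\varepsilon)\bigr)\sigma_I^2\leq A\sigma_I^2.
$$
If $I=[0,\eta]$ or $I=[1-\eta,1]$, then $I\not\subset B$, and $\det G_{\hat I}\geq\eta^2$ by (\ref{sub}). For small $\tau$ we are again in case (b), and $\osc_Iw\geq\sigma_I\geq\eta/4>\Theta H_1$. This contradicts Lemma \ref{LEMband}.
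\end{proof}

\subsection{Proof of Theorem \ref{THM3}}

Let $(X,d,\mu)$ be the limit. For three points we set
$$
\mathcal E(o,x,y):=d(o,x)^2+d(x,y)^2-\tfrac12d(o,y)^2\ \geq\ \tfrac12\bigl(d(o,x)-d(x,y)\bigr)^2.
$$
This quantity vanishes exactly when $x$ is a midpoint of $(o,y)$. Assumption (\ref{bishop}) is used only in the next lemma, whose proof follows Cabr\'e's version \cite{cabre} of the Alexandrov--Bakelman--Pucci method.

\begin{lemma}\label{LEMabp}
There is $C$ such that, if $d(o,x)\leq1/10$ and $0<r\leq1/10$, then
\begin{equation}\label{abp}
\mu\bigl(\{y\,|\,\mathcal E(o,x,y)<r^2\}\bigr)\leq C\mu\bigl(B(x,r)\bigr).
\end{equation}
On the tangent cones of $X$, (\ref{abp}) holds for all $o$, $x$ and $r$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMabp}]
By doubling and scaling, it suffices to prove (\ref{abp}) on the approximating manifolds, for $d(o,x),r\leq1/5$. Let $\mathcal E(o,x,y)<r^2$, and let $z$ minimize $\mathcal E(o,\cdot,y)+d_x^2$. Comparing with the value at $x$, we get $d(x,z)<r$ and $\mathcal E(o,z,y)<r^2$. Hence $d(z,y)<1$.

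The function $d_o^2+d_x^2+d_y^2$ is minimal at $z$, and its three terms are locally semiconcave. So the second difference quotients of each term at $z$ are bounded below. By \cite[Proposition 2.5]{cms}, $z$ is outside the cut loci of $o$, $x$ and $y$. Set $u=(d_o^2+d_x^2)/2$ and $T(z')=\exp_{z'}\nabla u(z')$. Then $T(z)=y$ and (see \cite[Section 4]{cms})
$$
d_zT=d_{\nabla u(z)}\exp_z\circ\,\Hess_z\bigl(u+d_y^2/2\bigr).
$$
The Hessian is nonnegative, and its trace is at most $3(N+\kappa)$. By (\ref{bishop}), $|\det d_zT|\leq\Lambda\,(3(N+\kappa)/n)^n$. We conclude by the area formula.
\end{proof}

\begin{proposition}\label{PROPflat}
Let $Y$ be a limit space satisfying $\MCP(0,N)$ and satisfying (\ref{abp}) for all $o,x,r$. Let $\varphi:Y\to\R^k$ be a submetry onto a Euclidean space such that $(Y,\varphi)$ is a chart. Then $\varphi$ is an isometry.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{PROPflat}]
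For $p\in\R^k$, and with $v=\varphi(y)-\varphi(x)$, set
$$
E_p(x,y):=d(x,y)^2-2p\cdot v+|p|^2=\bigl(d(x,y)^2-|v|^2\bigr)+|v-p|^2\geq0.
$$
Note that $E_p(x,y)=E_{-p}(y,x)$. As in the proof of Lemma \ref{LEMrank}, $\pm p\cdot\varphi$ are, up to constants, multiples of distance functions to arbitrarily far sets. So $p\cdot\varphi$ is harmonic, and $E_p$ has Laplacian at most $2N$ in each variable. The constants below do not depend on $p$.

\smallskip
\emph{Step 1: lifting translations.} As $\varphi$ is a submetry, $E_p(x,\cdot)$ has a zero $y$ and $E_{-p}(x,\cdot)$ has a zero $o$. Then $x$ is a midpoint of $(o,y)$, so $y$ is unique by Lemma \ref{LEMbranch}. We denote it by $\Phi_p(x)$. By uniqueness and properness, $\Phi_p(x)$ is continuous in $(p,x)$, and $\Phi_p^{-1}=\Phi_{-p}$.

\smallskip
\emph{Step 2: a stability estimate.} We claim that
\begin{equation}\label{stab}
d\bigl(y,\Phi_p(x)\bigr)^2\leq C\,E_p(x,y)\qquad\forall x,y\in Y.
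\end{equation}
Let $S_r=\{E_p(x,\cdot)<r^2\}$ and $o=\Phi_{-p}(x)$. We have $d(o,y)^2\geq|v+p|^2\geq4p\cdot v$, so $\mathcal E(o,x,y)\leq E_p(x,y)$. By (\ref{abp}),
$$
\mu(S_r)\leq C\mu\bigl(B(x,r)\bigr).
$$
If $y\in S_r$, then (\ref{mean}) shows that at least half of $B(y,r)$ lies in $S_{Cr}$. Hence $\mu(B(y,r))\leq C\mu(B(x,r))$. Exchanging $x$ and $y$, we get
\begin{equation}\label{balls}
C^{-1}\mu\bigl(B(x,r)\bigr)\leq\mu\bigl(B(y,r)\bigr)\leq C\mu\bigl(B(x,r)\bigr)\qquad\forall y\in S_r.
\end{equation}
It follows that a $2r$-separated subset of $S_r$ has at most $C$ points.

On the other hand $S_r$ is connected. Indeed, let $y\in S_r$, let $\gamma$ be a minimizing geodesic from $x$ to $y$, and set
$$
y_s=\Phi_{\varphi(y)-\varphi(\gamma(s))}\bigl(\gamma(s)\bigr),\qquad s\in[0,1].
$$
Then $\varphi(y_s)=\varphi(y)$ and $d(x,y_s)\leq d(x,y)$. So this path joins $\Phi_v(x)$ to $y$ inside $S_r$. Moving $v$ to $p$ along a segment joins $\Phi_v(x)$ to $\Phi_p(x)$ inside $S_r$.

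Being connected and covered by $C$ balls of radius $2r$, the set $S_r$ has diameter at most $Cr$. This proves (\ref{stab}).

\smallskip
\emph{Step 3: $\Phi_p$ is Lipschitz.} Let $d(x,x')=r$. The functions $E_p(\cdot,\Phi_p(x))$ and $E_p(\cdot,\Phi_p(x'))$ vanish at $x$ and $x'$ respectively. By (\ref{mean}) and doubling, both are at most $Cr^2$ at some $z\in B(x,r)$. By (\ref{stab}), both $\Phi_p(x)$ and $\Phi_p(x')$ are within $Cr$ of $\Phi_p(z)$.

\smallskip
\emph{Step 4: $\Phi_p$ is an isometry.} By Step 3 and (\ref{balls}), $\Phi_p$ is bi-Lipschitz and preserves null sets. Let $f$ be $1$-Lipschitz. Since $\varphi\circ\Phi_p=\varphi+p$, if (\ref{diff}) holds for $f$ at $\Phi_p(x)$, then it holds for $f\circ\Phi_p$ at $x$ with the same $P$. Since $\Lip(P\cdot\varphi)=|P|$ everywhere, we get $\Lip(f\circ\Phi_p)\leq1$ almost everywhere. Integrating along the geodesics of Definition \ref{DEFmcp} shows that $f\circ\Phi_p$ is $1$-Lipschitz. Taking distance functions for $f$, we see that $\Phi_p$ is $1$-Lipschitz. So is its inverse $\Phi_{-p}$.

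\smallskip
\emph{Step 5: conclusion.} The isometry $\Phi_p$ preserves each function $E_q$, so it commutes with each $\Phi_q$. By uniqueness, $t\mapsto\Phi_{tp}$ is a one-parameter group. So the maps $\Phi_{te_1},\dots,\Phi_{te_k}$ generate an isometric action of $\R^k$. An orbit $F$ is the image of a continuous section of $\varphi$, hence it is closed. The function $d(\cdot,F)$ is invariant under the action, so $P=0$ wherever (\ref{diff}) holds for it. As in Step 4 it is constant, so $Y=F$. Thus $\varphi$ is an injective submetry, that is, an isometry.
\end{proof}

Let us prove rectifiability. Let $(U,\varphi)$ be a chart of $X$ of rank $k$. Let $x$ be a density point of $U$ at which (F3) holds and $\|\cdot\|_x$ is Euclidean, and let $\hat\varphi:Y\to(\R^k,\|\cdot\|_x)$ be a blow-up at $x$. By Lemma \ref{LEMrank}, $Y$ has rank at most $k$. Since $\Lip(P\cdot\hat\varphi)=\|P\|_x^*$ everywhere, the components of $\hat\varphi$ have independent differentials, so $(Y,\hat\varphi)$ is a chart. By Proposition \ref{PROPflat}, $\hat\varphi$ is an isometry. Therefore all tangent cones at $x$ are isometric to $\R^k$, and
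$$
\lim_{y\to x}\frac{\|\varphi(y)-\varphi(x)\|_x}{d(x,y)}=1.
$$
Hence, up to a null set, $U$ is a countable union of Borel sets on which $\varphi$ is bi-Lipschitz. By (F4), $\mu\ll\mathcal H^k$ on each of them. By Lebesgue differentiation,
\begin{equation}\label{dim}
\lim_{r\to0}\frac{\log\mu(B(x,r))}{\log r}=k\qquad\mbox{for $\mu$-a.e. }x\in U.
\end{equation}

It remains to show that $k$ does not depend on the chart. As in \cite{cn}, we compare small balls along geodesics. Let $o,x,y,z$ be four consecutive equally spaced points on a minimizing geodesic, with $d(o,x)\leq1/10$. For every $y'$, the inequality $\frac12d(o,y')^2+d(y',z)^2\geq\frac13d(o,z)^2$ gives
$$
\mathcal E(o,x,y')\leq\mathcal E(x,y',z).
$$
As a function of $y'$, the right-hand side is nonnegative, vanishes at $y$, and has Laplacian bounded above near $y$. By (\ref{mean}), it is less than $Cr^2$ on half of $B(y,r)$ for small $r$. So (\ref{abp}) yields $\mu(B(y,r))\leq C\mu(B(x,r))$. By iteration and symmetry, small balls of equal radius centered at two interior points of a minimizing geodesic have comparable measures.

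Let $R_k$ be the set where the limit in (\ref{dim}) equals $k$, and suppose that $R_k$ and $R_l$ both have positive measure in some ball. For the random geodesic of (F1), the event $\{\gamma(0)\in R_k,\ \gamma(1)\in R_l\}$ has positive probability. The laws of $\gamma(t)$ have uniformly bounded densities. Approximating $1_{R_k}$ and $1_{R_l}$ in $L^1_{\rm loc}$ by continuous functions, we see that $\{\gamma(s)\in R_k,\ \gamma(1-s)\in R_l\}$ also has positive probability for small $s>0$. By the previous paragraph, $k=l$. This proves Theorem \ref{THM3}, and with it Theorem \ref{THM1}.

\section{Comments and open problems}\label{SECcomments}

\subsection{Limit spaces without curvature-dimension bounds}\label{SECexample}

Our limit spaces need not be RCD spaces. Let $f>0$ be smooth and periodic with $|f'|\leq f$, and consider the metric $dx^2+\varepsilon^2f(x)^2d\theta^2$ on $\R\times S^1$. Its curvature $-f''/f$ does not depend on $\varepsilon$. So there is $\delta=\delta(f)>0$ such that $\dot D/D\leq1/t+4$ for $t\leq\delta$.

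For small $\varepsilon$, Clairaut's relation shows that a minimizing geodesic of length at least $\delta$ makes a uniformly small angle $\alpha$ with the $x$-direction. The Jacobi field $j=f\cos\alpha$ then satisfies $|\dot j/j|\leq4/3$. The formula $D(t)=j(0)j(t)\int_0^tj^{-2}$ gives again
$$
\dot D/D\leq1/t+4\leq8\coth(4t).
$$
So these surfaces satisfy $\MCP(-32,3)$. Consequently $(\R,f\,dx)$ is a $(2,-32,3)$-limit space whenever $\log f$ is periodic and $1$-Lipschitz. If $\log f$ has a convex corner, this space satisfies no condition ${\rm CD}(K',\infty)$.

\subsection{The threshold in higher dimension}

The products of Rifford's metrics with $\R^{n-3}$ satisfy $\MCP(0,n+2)$. So for $n\geq3$ neither Theorem \ref{THM1} nor Theorem \ref{THM2} holds at $N=n+2$. We do not know the optimal thresholds for $n\geq4$, and they may be different for the two theorems. The proof of Theorem \ref{THM2} looks at one geodesic at a time, while a degeneration of Jacobi fields in a collapsed direction need not be visible in the limit. Does Theorem \ref{THM1} hold for all $N<n+2$?

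\subsection{Spaces without smooth approximations}

Smooth approximations are essential in our proof of (\ref{abp}). The rest of the argument relies on (F1)--(F4), the Hilbertian structure and the Laplacian comparison. It is natural to ask whether every infinitesimally Hilbertian $\MCP(K,N)$ space with $N<5$ has Euclidean tangent cones almost everywhere. We have not been able to prove this. A positive answer would show that the Heisenberg group has the least curvature exponent among all unrectifiable spaces of this kind.

\end{document}
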